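\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Hyp}{\mathcal{H}^{\mathrm{hyp}}(4)}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title{Orbits of Hyperelliptic Square-Tiled Surfaces in Genus Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The group $\SL(2,\ZZ)$ permutes the primitive surfaces tiled by $n$ squares in the hyperelliptic component of the minimal stratum in genus 3.
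We show that, for all sufficiently large $n$, there are four orbits when $n$ is odd and three when $n$ is even, distinguished by the positions of the Weierstrass points.
This proves the hyperelliptic part of a conjecture of Delecroix--Leli\`evre for all but finitely many $n$, and it determines the orbit closures in this component up to finitely many exceptions.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
A \emph{square-tiled surface} is a translation surface covering $\RR^2/\ZZ^2$ with branching only over the origin.
It is \emph{primitive} if it covers no square-tiled surface besides itself and this torus.
The $\SL(2,\ZZ)$-orbits of such surfaces give rise to arithmetic Teichm\"uller curves.

Let $\Hyp$ be the hyperelliptic component of the stratum of genus 3 surfaces with one cone point.
A square-tiled surface in $\Hyp$ has seven Weierstrass points besides the cone point, and each lies over a 2-torsion point of $\RR^2/\ZZ^2$.
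Say $\ell_0$ of them lie over the origin and $\ell_1,\ell_2,\ell_3$ over the other three points.
The \emph{HLK invariant} $(\ell_0,[\ell_1,\ell_2,\ell_3])$, whose last three entries are unordered, is constant on orbits.
Delecroix and Leli\`evre conjectured from computer experiments that it classifies the orbits of primitive surfaces with $n>8$ squares (see Matheus--M\"oller--Yoccoz \cite[Conjecture 6.8]{MMY}).
We prove this for large $n$:

\begin{theorem}\label{thm:main}
There is an $n_0$ such that, for $n\ge n_0$, two primitive surfaces in $\Hyp$ with $n$ squares lie in the same $\SL(2,\ZZ)$-orbit if and only if they have the same HLK invariant.
For odd $n$ there are four orbits, with invariants
\[
(4,[1,1,1]),\quad (2,[3,1,1]),\quad (0,[5,1,1]),\quad (0,[3,3,1]).
\]
For even $n$ there are three orbits, with invariants
\[
(3,[2,2,0]),\quad (1,[4,2,0]),\quad (1,[2,2,2]).
\]
\end{theorem}

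Section~\ref{subsec:overview} sketches the argument.
It shares several tools with Freedman's classification of the periodic points of Prym eigenforms \cite{Freedman}.
He works on a \emph{prototype}, where a multi-twist can be computed cylinder by cylinder, and extracts information from the incommensurability of two regions.
He then uses \emph{butterfly moves} to reach new parabolic directions, after choosing a \emph{good} prototype for which the result of the move is under control.
All ratios are rational on a square-tiled surface, so we use coprimality in place of incommensurability.
If the circumference of one cylinder is nearly coprime to the others, then powers of the multi-twist move that cylinder almost freely and fix the rest.
We use this freedom to prescribe the outcome of a butterfly move.

\subsection*{Applications of Theorem~\ref{thm:main}}
We record three consequences.
\begin{itemize}
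\item \textbf{Orbit closures}:
Nguyen--Wright \cite{NW} proved that every $\GL^+(2,\RR)$-orbit in $\Hyp$ is closed or dense.
Together with Eskin--Filip--Wright \cite[Theorem 1.5]{EFW}, this implies that only finitely many closed orbits are nonarithmetic.
Each arithmetic one contains a primitive square-tiled surface \cite{GJ}, so we obtain:
\begin{corollary}
With finitely many exceptions, the proper $\GL^+(2,\RR)$-orbit closures in $\Hyp$ are the closed orbits generated by the surfaces in Theorem~\ref{thm:main}.
\end{corollary}

\item \textbf{Growth of orbits}:
Jeffreys--Matheus \cite[\S1.2]{JM} state the conjecture that orbits lying in no smaller arithmetic subvariety of a stratum $\mathcal H$ have size at least a constant times $n^{\dim\mathcal H-1}$.
We confirm it for $\Hyp$ in Section~\ref{subsec:growth}:
\begin{corollary}\label{cor:growth}
There is a $c>0$ such that every orbit of primitive surfaces in $\Hyp$ with $n$ squares has at least $cn^5$ elements.
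\end{corollary}

\item \textbf{Orbit graphs}:
Assuming the Delecroix--Leli\`evre conjecture and this lower bound, Jeffreys--Matheus \cite[\S1.1]{JM} showed that the orbit graphs with invariant $(1,[4,2,0])$, formed with the two parabolic generators, have Euler characteristics tending to infinity in absolute value.
Only large $n$ matter for that statement, so it is now unconditional.
\end{itemize}

\subsection*{Previous Work}
Hubert--Leli\`evre \cite{HL} classified the orbits in $\mathcal H(2)$ for prime $n$, and McMullen \cite{McMullen} did so for all $n$.
Both arguments twist cylinders of coprime circumferences independently, and the second introduced butterfly moves.
Lanneau--Nguyen \cite{LN3,LN4} treated the Prym loci in $\mathcal H(4)$ and $\mathcal H(6)$, and Duryev \cite{Duryev} settled infinitely many cases in $\mathcal H(1,1)$.
These results concern loci of rank two, where real multiplication supplies a short list of prototypes.
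The component $\Hyp$ has rank three, and we know of no published classification of the orbits in it for infinitely many $n$.
Decompositions of its surfaces closely related to ours appear in Nguyen \cite{Nguyen}.

\begin{remark}
Our $n_0$ is not effective, because Proposition~\ref{prop:seed} relies on Eskin--Mirzakhani--Mohammadi \cite{EMM}.
The conjecture predicts that $n_0=9$ works.
It also makes a prediction for the odd component of $\mathcal H(4)$, which we do not address.
\end{remark}

\subsection*{Outline of Paper}
Section~\ref{sec:background} introduces the prototypes and butterfly moves, along with the group theory and the sieve that we need.
Section~\ref{sec:twist} describes the orbit of a prototype under a multi-twist.
Section~\ref{sec:proof} proves Theorem~\ref{thm:main}, starting from a prototype that we construct in Appendix~\ref{app:seed}.

\section{Background}\label{sec:background}
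\subsection{Flat Geometry}
A surface in $\Hyp$ has a single cone point, of angle $10\pi$.
Since 5 is prime, it is not a proper translation cover of a surface of genus at least 2.
So a square-tiled surface in $\Hyp$ is primitive exactly when its periods generate $\ZZ^2$.

We write $x\wedge y=\det(x,y)$, and $e_1,e_2$ for the standard basis of $\ZZ^2$.
Let $x\in\ZZ^2$ be nonzero and let $\Lambda\subset\ZZ^2$ be a lattice of covolume $A$.
Let $c(x)$ be the gcd of the coordinates of $x$, let $c(\Lambda)$ be the gcd of all coordinates of vectors in $\Lambda$, and let $[x,\Lambda]$ be the positive generator of $x\wedge\Lambda$.
Then
\begin{equation}\label{eq:divides}
c(x)\mid[x,\Lambda],\qquad c(\Lambda)\mid[x,\Lambda],\qquad [x,\Lambda]\mid c(x)A .
\end{equation}
An integer is \emph{supported on} $M$ if each of its prime factors divides $M$.

\subsection{Prototypes}\label{subsec:prototypes}
A \emph{prototype} is a tuple $\phi=(u_1,w_1;v,z;u_2,w_2)$ of vectors in $\RR^2$ such that
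\begin{itemize}
\item the areas $A_1=u_1\wedge w_1$, $Y=v\wedge z$ and $A_2=u_2\wedge w_2$ are positive, and
\item with $\Lambda_i=\ZZ u_i+\ZZ w_i$, the closed segment $[0,v]$ embeds in $\RR^2/\Lambda_1$ and $[0,z]$ embeds in $\RR^2/\Lambda_2$.
\end{itemize}
Slit the two tori along these segments, and take a \emph{central parallelogram} with sides $v$ and $z$.
Glue its two $v$-sides to the first slit and its two $z$-sides to the second.
The resulting surface $X(\phi)$ has area $A_1+Y+A_2$ and one cone point, of angle $10\pi$.
Rotating the three pieces by $\pi$ gives an involution with eight fixed points, so $X(\phi)\in\Hyp$.
The \emph{mirror} prototype $(u_2,w_2;z,-v;u_1,w_1)$ defines the same surface.

The six vectors are the periods of a symplectic basis of $H_1(X(\phi),\ZZ)$, so they are local coordinates on $\Hyp$.
We regard $\phi$ as a homomorphism on a fixed lattice $H$ with symplectic basis $u_1,w_1,v,z,u_2,w_2$, where $\langle u_i,w_i\rangle=\langle v,z\rangle=1$.
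We use the same letters for these classes and their images.

Outside Appendix~\ref{app:seed}, every prototype satisfies $\phi(H)=\ZZ^2$ and has area $n$.
For integer vectors, the embedding conditions read $[v,\Lambda_1]<A_1$ and $[z,\Lambda_2]<A_2$.
We write $\phi\sim\phi'$ if $X(\phi)$ and $X(\phi')$ lie in the same $\SL(2,\ZZ)$-orbit.

The regular Weierstrass points are the center of the parallelogram and three half-period translates of the midpoint of each slit.
Doubling their positions gives the images under $\phi$ of the seven classes
\begin{equation}\label{eq:seven}
v+u_1,\quad v+u_1+w_1,\quad v+w_1,\quad v+z,\quad z+w_2,\quad z+u_2+w_2,\quad z+u_2
\end{equation}
in $H/2H$.
So the HLK invariant counts how often each element of $\FF_2^2$ occurs among these images, and it makes sense for any surjection $H\to\FF_2^2$.
The classes \eqref{eq:seven} span $H/2H$ and sum to zero.
Hence $\ell_1\equiv\ell_2\equiv\ell_3\pmod 2$, and at least two of these numbers are nonzero.
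This leaves the seven invariants in Theorem~\ref{thm:main}.
Table~\ref{tab:types} realizes each of them.

\begin{table}[ht]
\centering
\begin{tabular}{@{}cccc@{}}
\toprule
HLK invariant & $(u_1,w_1)$ & $(u_2,w_2)$ & area\\ \midrule
$(4,[1,1,1])$ & $(0,e_1)$ & $(0,e_2)$ & odd\\
$(2,[3,1,1])$ & $(0,e_1)$ & $(0,e_1+e_2)$ & odd\\
$(0,[5,1,1])$ & $(0,e_2)$ & $(0,e_1)$ & odd\\
$(0,[3,3,1])$ & $(0,e_1+e_2)$ & $(0,e_1+e_2)$ & odd\\ \midrule
$(3,[2,2,0])$ & $(0,e_1)$ & $(e_1,e_2)$ & even\\
$(1,[4,2,0])$ & $(0,e_2)$ & $(e_1,e_2)$ & even\\
$(1,[2,2,2])$ & $(0,e_1+e_2)$ & $(e_1,e_2)$ & even\\ \bottomrule
\end{tabular}
\smallskip
\caption{Surjections $H\to\FF_2^2$ with $(v,z)=(e_1,e_2)$.}
\label{tab:types}
\end{table}

\subsection{Butterfly Moves}
We use the following version of McMullen's change of splitting \cite{McMullen}.
Primes denote quantities attached to the new prototype.

\begin{lemma}\label{lem:butterfly}
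Let $\phi$ be a prototype with $0<v\wedge w_1\le A_1$, and let $j\in\ZZ$.
Put $W=w_1+z$, $\Delta=w_1\wedge z$ and
\[
\phi'=(u_1+jW,\,w_1;\ v+jW,\,z;\ u_2,w_2),
\]
so that
\[
A_1'=A_1-j\Delta,\qquad Y'=Y+j\Delta,\qquad v'\wedge w_1=v\wedge w_1-j\Delta.
\]
If $Y'>0$ and $v'\wedge w_1>0$, then $\phi'$ is a prototype and $X(\phi')=X(\phi)$.
\end{lemma}
\begin{proof}
The first slit torus is the union of a parallelogram with sides $v,w_1$ and a cylinder, possibly of height zero, with core $w_1$ and cross-section $u_1-v$.
This parallelogram and the central one form an annulus.
If $\gamma$ is the periodic polygonal line with edges $w_1,z,w_1,z,\dots$, then the annulus is the region between $\gamma$ and $\gamma+v$, modulo translation by $W$.

Now $\gamma+v=\gamma+v'$, and $v'$ crosses both edges of $\gamma$ in the same sense as $v$.
So the annulus is also a union of two parallelograms with sides $v',w_1$ and $v',z$.
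The first of these and the cylinder form a torus with lattice $\ZZ(u_1-v+v')+\ZZ w_1=\Lambda_1'$, slit along $v'$.
Since $0<v'\wedge w_1\le A_1'$, the slit could fail to embed only if $v'\in u_1'+\ZZ w_1$, and this would give $v\in\Lambda_1$.
\end{proof}

We call this a \emph{left} move, and the same move on the mirror a \emph{right} move.
A left move preserves $z$, $\Lambda_2$, the number $[z,\Lambda_1]$, and the residue of $Y$ modulo $[z,\Lambda_1]$.

\subsection{Monodromy}
Let $\tau_1,\dots,\tau_6$ be the transvections $x\mapsto x+\langle x,b\rangle b$ of $H$, where $b$ runs through
\[
w_1,\quad u_1,\quad w_1+z,\quad w_2-v,\quad u_2,\quad w_2 .
\]
A left move replaces $\phi$ by $\phi\tau_3^j$, and a right move replaces it by $\phi\tau_4^j$.
The other four transvections change the bases of $\Lambda_1$ and $\Lambda_2$.
The six classes form a basis of $H$ whose intersection graph is a path.
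By a theorem of A'Campo \cite{ACampo}, the group $\Gamma=\langle\tau_1,\dots,\tau_6\rangle$ therefore contains the level two congruence subgroup of $\Sp(H)$.

\begin{lemma}\label{lem:witt}
Let $\phi,\phi':H\to(\ZZ/m)^2$ be surjections with the same value of $A_1+Y+A_2$.
If $m$ is even, suppose that they have the same HLK invariant.
Then $\phi\gamma=h\phi'$ for some $\gamma\in\Gamma$ and $h\in\SL(2,\ZZ)$.
\end{lemma}
\begin{proof}
The $\tau_i$ act on the list \eqref{eq:seven} by the six adjacent transpositions.
So if $m$ is even we can arrange that $\phi\equiv\phi'\pmod2$.
Since $\Sp(6,\ZZ)$ surjects onto every $\Sp(6,\ZZ/k)$, it is enough to relate $\phi$ to $\phi'$ by a symplectic matrix modulo each prime power dividing $m$, with the matrix trivial modulo 2 when the prime is 2.

View $\phi$ as a pair $(x,y)$ in the dual of $H$, so that its area is $\langle x,y\rangle$.
Modulo an odd prime we use Witt's theorem.
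For the inductive step, let $k\ge1$ and $\phi'\equiv(x+p^kx',y+p^ky')\pmod{p^{k+1}}$.
Equality of areas gives $\langle x',y\rangle\equiv\langle y',x\rangle\pmod p$.
As $x$ and $y$ are independent modulo $p$, there is a symmetric form $\beta$ over $\FF_p$ with $\beta(x,\cdot)=\langle x',\cdot\rangle$ and $\beta(y,\cdot)=\langle y',\cdot\rangle$.
Write $\beta=\langle\xi\,\cdot,\cdot\rangle$.
Then $1+p^k\xi$ is symplectic modulo $p^{k+1}$ and carries $\phi$ to $\phi'$.
\end{proof}

Taking $m=2$ shows that the HLK invariant determines the parity of the area, as listed in Table~\ref{tab:types}.
The next lemma is a simple case of ``escape from subvarieties'' (compare Eskin--Mozes--Oh \cite{EMO}).

\begin{lemma}\label{lem:escape}
For every odd prime $p$ and every surjection $\phi:H\to\FF_p^2$, there is a word $\gamma$ in the $\tau_i$, of length bounded by an absolute constant, such that $A_1YA_2\ne0$ for $\phi\gamma$.
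\end{lemma}
\begin{proof}
Every element of $\FF_p$ is a sum of three nonzero elements, so Lemma~\ref{lem:witt} gives such a $\gamma$ of some length.
Let $V_k$ be the span of the translates of the polynomial $A_1YA_2$ by words of length at most $k$.
These spaces increase inside the space of sextics in twelve variables, and $V_k$ is $\Gamma$-invariant as soon as $V_k=V_{k+1}$.
So for a bounded $k$, the space $V_k$ contains all translates, and it does not vanish identically at $\phi$.
\end{proof}

\subsection{A Sieve}
A pair $(f,g)$ of integer polynomials of degree at most one is \emph{coprime} if $f$ and $g$ are not both zero and have no common nonconstant factor.
Its \emph{content} is the gcd of all its coefficients.
Let $q$ be the product of the primes less than 28.
The following is a quantitative special case of Ekedahl's sieve \cite{Ekedahl}.

\begin{lemma}\label{lem:sieve}
There is a constant $C$, supported on $q$, with the following property.
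Fix $\varepsilon>0$, and take at most 14 coprime pairs in one or two variables, with coefficients bounded by a fixed power of $n$.
If $n$ is large, then every box with sides at least $n^\varepsilon$ contains an integer point $s$ such that, for each pair, $\gcd(f(s),g(s))$ divides $C$ times the content.
\end{lemma}
\begin{proof}
We begin with one variable, and allow each pair to be a finite list of polynomials with no common root.
Divide each list by its content.
The gcd of its values then divides a nonzero integer $R$ of polynomial size, which is a constant in the list or the resultant of two of its members.
For a prime $p$, let $p^{e}$ be its least power that is at least 28.
The $s$ at which $p^e$ divides the whole list lie in one class modulo $p^e$, and there are none unless $p\mid R$.
So the lists together exclude at most half of the classes modulo $p^e$.

Let $\omega=O(\log n/\log\log n)$ be the number of primes dividing some $R$.
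By inclusion--exclusion, at least $2^{-\omega}n^\varepsilon-15^\omega>0$ integers in the interval avoid all excluded classes.
At such an integer each gcd divides $C_0=\prod_{p<28}p^{e-1}$.

For two variables, write $f=\alpha s_1+f_0(s_2)$ and $g=\beta s_1+g_0(s_2)$.
If $(\alpha,\beta)\neq(0,0)$, then the polynomial $\beta f_0-\alpha g_0$ is nonzero.
Choose $s_2$ in a subinterval free of roots of these polynomials, by applying the first case to the lists $(\alpha,\beta,f_0,g_0)$.
Then choose $s_1$ by applying it to the pairs $(f,g)$.
This proves the lemma with $C=C_0^2$.
\end{proof}

\begin{remark}\label{rem:freeze}
Suppose that a pair has gcd $G$ at a point $s_0$.
If we apply Lemma~\ref{lem:sieve} on the progression $s\equiv s_0\pmod{qG^2}$, then at the resulting point this pair has gcd exactly $G$.
Indeed, the congruence fixes the valuations at primes dividing $qG$, and no other prime divides $C$ or the content.
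We call this \emph{freezing} the gcd.
\end{remark}

\section{Orbits of a Multi-twist}\label{sec:twist}
In the direction $v$, the first torus of $X(\phi)$ is a single cylinder.
We now measure how independently it can be twisted.
Let $G_L=[v,\Lambda_2]$, and let $a_L\in[0,G_L)$ be the residue of $Y$ modulo $G_L$.
Put
\[
K_L=(n-a_L)(n-a_L+G_L),\qquad D_L=[v,\Lambda_1]\gcd(A_1,K_L),\qquad Q_L=G_LD_L .
\]
We call $Q_L$ the \emph{left defect}.
The mirror prototype defines $G_R=[z,\Lambda_1]$, $K_R$, $D_R$ and the \emph{right defect} $Q_R$.
Left moves preserve $G_R$ and $Q_R$, and right moves preserve $G_L$ and $Q_L$.
All these numbers are $\SL(2,\ZZ)$-invariant.

\begin{lemma}\label{lem:twist}
Let $(u,w)\equiv(u_1,w_1)\pmod{D_L^2}$ span a lattice $\Lambda$ with $u\wedge w=A_1$ and $[v,\Lambda]=[v,\Lambda_1]$.
Then $(u,w;v,z;u_2,w_2)\sim\phi$.
\end{lemma}
\begin{proof}
Choose coordinates in which $v=(k,0)$, and let $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.
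Let $\nu=\lfloor Y/G_L\rfloor$.
A horizontal leaf of $\RR^2/\Lambda_2$ has length $kA_2/G_L$.
If it misses the endpoints of the slit, it crosses the slit $\nu$ or $\nu+1$ times, and each crossing adds $k$ to its length in $X(\phi)$.
As $k\mid G_L$, every horizontal cylinder outside the first torus has circumference dividing
\[
\Pi=(A_2+\nu G_L)(A_2+(\nu+1)G_L)=(n-A_1-a_L)(n-A_1-a_L+G_L).
\]
These cylinders have integer heights, so $T^\Pi$ acts on each by a power of a Dehn twist.
Hence, for every $s\in\ZZ$, replacing $\Lambda_1$ by $T^{s\Pi}\Lambda_1$ gives the surface $T^{s\Pi}X(\phi)$.

Write $\Lambda_1=\ZZ(m,0)+\ZZ(t,g)$, where $kg=[v,\Lambda_1]$ and $mg=A_1$.
The replacements above change $t$ by any multiple of $\gcd(g\Pi,m)$.
Since $\Pi\equiv K_L\pmod{A_1}$, this number divides $\gcd(D_L,m)$.

By hypothesis $\Lambda=\ZZ(m,0)+\ZZ(t',g)$ for some $t'$, and $\Lambda$ contains a vector $(x,gy)$ congruent to $(t,g)$ modulo $D_L^2$.
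Then $y\equiv1\pmod{D_L}$ and $x\equiv yt'\pmod m$.
It follows that $t'\equiv t$ modulo $\gcd(D_L,m)$.
\end{proof}

The next lemma uses this freedom to put a chosen vector into $\Lambda_1$.

\begin{lemma}\label{lem:replace}
Let $M$ be a multiple of $(D_LG_R)^2$, and let $e$ be the largest divisor of $c(w_1)$ supported on $M$.
Suppose that $w\equiv w_1\pmod{eM}$, and that
\[
c(w),\qquad\gcd(A_1,v\wedge w),\qquad\gcd(A_1,w\wedge z)
\]
are supported on $M$.
Then there is a $u\equiv u_1\pmod M$ with $u\wedge w=A_1$ and $(u,w;v,z;u_2,w_2)\sim\phi$.
The new prototype has the same $G_R$ and $Q_R$.
\end{lemma}
\begin{proof}
We have $c(w)=e$, and $A_1-u_1\wedge w=u_1\wedge(w_1-w)$ is divisible by $eM$.
So it equals $M\xi\wedge w$ for some $\xi\in\ZZ^2$.
Put $u=u_1+M\xi$ and $\Lambda=\ZZ u+\ZZ w$.

We claim that $[v,\Lambda]=[v,\Lambda_1]$ and $[z,\Lambda]=[z,\Lambda_1]$.
At primes dividing $M$, this follows from the congruence of the bases.
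Any other prime $p$ divides neither right-hand side, and hence divides neither $c(v)$ nor $c(z)$.
If $p\nmid A_1$, then $p$ divides neither left-hand side, by \eqref{eq:divides}.
If $p\mid A_1$, the same holds because $p$ divides neither $v\wedge w$ nor $w\wedge z$.
Now apply Lemma~\ref{lem:twist}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
\subsection{Overview of the proof}\label{subsec:overview}
We start from the following prototype, which is constructed in Appendix~\ref{app:seed}.

\begin{proposition}\label{prop:seed}
Let $\delta>0$.
For large $n$, every primitive surface in $\Hyp$ with $n$ squares is $X(\phi)$ for a prototype with $A_1,A_2\ge 0.3n$ and $G_LG_R\le n^\delta$.
\end{proposition}

We first use butterfly moves, as in the Euclidean algorithm, to make the central parallelogram thin.
A long one-parameter family of moves then becomes available, and the sieve finds a member with small $D_L$.
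After that, Lemma~\ref{lem:replace} lets us carry out a move with prescribed residues while keeping the defects small.
A bounded number of such moves leads to a \emph{good} prototype, whose defects are bounded and whose residue modulo a fixed integer depends only on $n$ and the HLK invariant.
Finally, we show that all good prototypes lie in one orbit.

Below, $\theta>0$ is smaller than an absolute constant and $n$ is large in terms of $\theta$.
The constants in $O(\theta)$ are absolute.
Whenever we use the sieve, the entries of $v$ and $z$ are at most a constant times $Y$.
We can also compute $[\,\cdot\,,\Lambda_2]$ from a basis with entries at most $n$, so all coefficients have polynomial size.

\subsection{Making the defects small}
\begin{lemma}\label{lem:first}
Suppose that $A_1\ge n/5$ and $G_R\le n^\theta$.
Then left moves and changes of basis in $\Lambda_1$ lead to a prototype with $Y'D_L'\le n^{O(\theta)}$.
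\end{lemma}
\begin{proof}
Write $G=G_R$.
A primitive vector $b\in\Lambda_1$ parallel to $z$ satisfies $|v\wedge b|=A_1Y/G$.

Suppose first that $Y>G$.
Minkowski's theorem on linear forms gives a primitive $w\in\Lambda_1$ with $0\le v\wedge w\le A_1$ and $|w\wedge z|<Y$.
Here $v\wedge w\neq0$ because the slit embeds, and $w\wedge z\ne0$ because $|v\wedge b|>A_1$.
Take $w_1=w$, and apply Lemma~\ref{lem:butterfly} with $j=\pm1$ chosen so that $j\Delta<0$.
This decreases $Y$, increases $A_1$ and preserves $G$.
By repeating it we may assume that $Y\le G$.

Next we find $w\in\Lambda_1$ with $w\wedge z=\pm G$ and
\[
A_1/4\le y:=v\wedge w<A_1 .
\]
Put $d=A_1Y/G\le A_1$.
On the vectors with $w\wedge z=\pm G$, the values of $v\wedge w$ form two progressions $\pm y_0+d\ZZ$ with $0\le y_0<d$.
If $d\le3A_1/4$, either progression contains a suitable value.
Otherwise take $y=\max(y_0,d-y_0)$.
This equals $A_1$ only if $y_0=0$ and $d=A_1$, which would give $[v,\Lambda_1]=A_1$.

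The vector $w$ is primitive in $\Lambda_1$, so we may take $w_1=w$.
For $1\le t<A_1/(4G)$, apply Lemma~\ref{lem:butterfly} with $j=\pm t$ chosen so that $j\Delta=tG$.
Then $A_1'=A_1-tG$, $Y'=Y+tG$ and $v'\wedge w=y-tG$.
By \eqref{eq:divides},
\[
[v',\Lambda_1']\ \text{ divides }\ \gcd(y-tG,\,Y+tG)\cdot\gcd(y-tG,\,A_1-tG).
\]
The two pairs on the right are coprime polynomials in $t$, with contents dividing $G$.
The number $G_L'$ is the gcd of a third pair $(v'\wedge u_2,v'\wedge w_2)$, which is coprime because $v\wedge(w+z)=y+Y\ne0$.
Let $F$ be its content.
We will apply Lemma~\ref{lem:sieve} to these three pairs and a fourth one that controls $\gcd(A_1',K_L')$.

\begin{itemize}
\item[(a)] \textbf{Suppose that $F>3n^{2\theta}$.}
Restrict to $t\le 2n^\theta$.
Then $Y'<F\le G_L'$, so $a_L'=Y'$ and $K_L'\equiv A_2(A_2+G_L')\pmod{A_1'}$.
The sieve will give $G_L'=Fk$ with $k\mid C$.
We therefore take the fourth pair to be $\bigl(A_1',\,A_2\prod_{k\mid C}(A_2+Fk)\bigr)$, whose content divides $G$.

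\item[(b)] \textbf{Suppose that $F\le3n^{2\theta}$.}
Find a value of $t$ with $G_L'\le CF$, and freeze $G_L'$ as in Remark~\ref{rem:freeze}.
On the resulting progression, $Y'$ is constant modulo the frozen value, so $K_L'$ is a known constant.
We take the fourth pair to be $(A_1',K_L')$ and restrict to $t\le n^{7\theta}$.
All contents are now at most $n^{O(\theta)}$.
\end{itemize}
In either case the sieve gives a $t$ with $Y'D_L'\le n^{O(\theta)}$.
\end{proof}

\begin{lemma}\label{lem:move}
Suppose that $A_1\ge n/5$.
Let $M$ be a common multiple of $q$, $(D_LG_R)^2$ and $c(\Lambda_2)$, with $MY\le n^\theta$.
For every $j_0\in\ZZ$ there is a prototype $\phi'\sim\phi$ such that
\begin{itemize}
\item $\phi'\equiv\phi\tau_3^{j_0}\pmod M$;
\item $z$, $\Lambda_2$, $G_R$ and $Q_R$ are unchanged; and
\item $Q_L'$ is supported on $M$, and $Y'Q_L'\le n^{O(\theta)}$.
\end{itemize}
\end{lemma}
\begin{proof}
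Choose coordinates with $z=(0,k)$ and $v=(Y/k,v_2)$, where $0\le v_2<Y/k$.
By \eqref{eq:divides}, the numbers $c(v)$, $c(z)$ and $c(\Lambda_1)$ divide $M$.

We first replace $w_1$ by $w_1+Mtu_1$, so that the number $e$ of Lemma~\ref{lem:replace} divides $Mc(\Lambda_1)$ and hence $M^2$.
To choose $t$, consider each prime $p\mid M$.
If $c(w_1)$ has larger valuation than $Mc(\Lambda_1)$, take $t\equiv1\pmod p$.
Otherwise take $t$ divisible by a high power of $p$.

By Lemma~\ref{lem:sieve}, there is a $j\equiv j_0\pmod M$ with $0<j\le2n^{2\theta}$ such that $\gcd(j,A_1A_2)$ is supported on $M$.
Consider the vectors $w=(x,y)\in w_1+M^3\ZZ^2$ with
\[
n^{20\theta}\le x\le2n^{20\theta},\qquad n^{1/2}\le y\le2n^{1/2}.
\]
They satisfy $0<j\,w\wedge z<v\wedge w<A_1$.
So whenever Lemma~\ref{lem:replace} lets us replace $w_1$ by $w$, we can follow it by the move of Lemma~\ref{lem:butterfly} with parameter $j$.
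The result $\phi'$ satisfies the first two conclusions, and
\[
v'=v+j(w+z),\qquad A_1'=A_1-j\,w\wedge z,\qquad Y'=Y+j\,w\wedge z\le n^{O(\theta)}.
\]

Writing $v'=(v_1',v_2')$, consider the following pairs as functions of a parameter $s\in\ZZ^2$ for the coset $w_1+M^3\ZZ^2$:
\begin{equation}\label{eq:pairs}
\begin{gathered}
(x,y),\qquad (A_1,\,v\wedge w),\qquad (A_1,\,w\wedge z),\\
(v_1',v_2'),\qquad (A_1',\,v'\wedge w),\qquad (v'\wedge u_2,\,v'\wedge w_2),\qquad (A_1',K_L').
\end{gathered}
\end{equation}
For the moment, treat $K_L'$ as a nonzero constant.
Each pair is coprime, since it either contains a nonzero constant or has independent linear parts.
Each content divides $jM^4$, so it is at most $n^{O(\theta)}$.

The contents are also supported on $M$.
Indeed, let $p\nmid M$.
If $p\nmid j$, then every pair contains a function that is nonconstant modulo $p$.
If $p\mid j$, this is still true of the first three pairs.
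In that case $v'\equiv v\not\equiv0$, $A_1'\equiv A_1\not\equiv0$ and $A_2\not\equiv0$ modulo $p$, so the last four pairs do not vanish either.

The sixth pair has gcd $G_L'$.
Apply Lemma~\ref{lem:sieve} to it alone, obtaining a value $G_L'\le2Cn^{6\theta}$ supported on $M$, and freeze this value.
Now $w$ ranges over a coset of $M^3q(G_L')^2\ZZ^2$, whose modulus is at most $n^{16\theta}$ and is supported on $M$.
On this coset $Y'$ is constant modulo $G_L'$, so $K_L'$ is a known constant.

Applying the sieve to all seven pairs gives a $w$ for which their gcds are supported on $M$ and are at most $n^{O(\theta)}$.
The first three gcds allow us to use Lemma~\ref{lem:replace}.
By \eqref{eq:divides}, $[v',\Lambda_1']$ divides $c(v')\gcd(A_1',v'\wedge w)$.
So $Q_L'$ divides the product of the last four gcds.
\end{proof}

\subsection{Good prototypes}
Fix $n$ and an HLK invariant of the right parity.
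Put $m_0=2^{12}q$ and $m=m_0^2$.
Choose once and for all a homomorphism $\phi^*:H\to(\ZZ/m)^2$ such that
\begin{itemize}
\item $\phi^*$ reduces modulo 2 to the corresponding row of Table~\ref{tab:types};
\item $(v^*,z^*)=(e_1,e_2)$ and $A_1^*+1+A_2^*=n$; and
\item neither $A_i^*$ is divisible by 8 or by an odd prime factor of $q$.
\end{itemize}
This is possible at odd primes because every residue is a sum of two nonzero residues.
At the prime 2, each $w_i$ in the table is nonzero, so $A_i^*$ can be any residue of the right parity.
One of the choices $A_1^*\equiv2$ or $4\pmod 8$ then gives $A_2^*\not\equiv0\pmod4$.

We call a prototype \emph{good} if
\[
\phi\equiv\phi^*\!\!\pmod m,\qquad Q_LQ_R\text{ is supported on }q,\qquad A_1,A_2\ge n/5,\qquad Y\le3n^{1/20}.
\]

\begin{proposition}\label{prop:good}
For large $n$, the orbit of every primitive surface with $n$ squares and the given HLK invariant contains a good prototype with $A_1,A_2\ge n/4$ and $Y\le n^{1/20}$.
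\end{proposition}
\begin{proof}
Start with the prototype of Proposition~\ref{prop:seed}, for a small $\delta$.
Then $G_R$ and $c(\Lambda_2)$ are at most $n^\delta$.
Applying Lemma~\ref{lem:first} and then Lemma~\ref{lem:move} gives $Q_L\le n^{O(\delta)}$, and in particular bounds $G_L$ and $c(\Lambda_1)$.
We can therefore apply the same two lemmas to the mirror, which does not change $Q_L$.
We reach a prototype $\phi$ with $YQ_LQ_R\le n^{O(\delta)}$.

Put $M=mQ_LQ_R$.
By Lemma~\ref{lem:witt}, there are a word $\gamma$ in the $\tau_i$ and a matrix $h\in\SL(2,\ZZ)$ with $\phi\gamma\equiv h\phi^*\pmod m$.
We may take $\gamma$ of bounded length, because $\Sp(6,\ZZ/m)$ is a fixed finite group.
For each prime $p\mid M$ with $p\nmid q$, take the word given by Lemma~\ref{lem:escape}.
By inserting zero exponents, write all of these words in the form
\[
\tau_1^{j_1}\cdots\tau_6^{j_6}\,\tau_1^{j_7}\cdots\tau_6^{j_{6N}},
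\]
with $N$ an absolute constant.
By the Chinese remainder theorem, one choice of exponents reproduces each word at its own primes.

We carry out this word modulo $M$, one letter at a time.
Powers of $\tau_1,\tau_2,\tau_5,\tau_6$ are changes of basis.
For powers of $\tau_3$ and $\tau_4$ we use Lemma~\ref{lem:move} and its mirror, with modulus $M$ times the square of the product of the current defects.
The defects stay supported on $M$.
After the last letter, apply $h^{-1}$.

The result is congruent to $\phi^*$ modulo $m$.
A prime $p\mid M$ with $p\nmid q$ does not divide $A_1YA_2$, so by \eqref{eq:divides} it divides neither defect.
Thus the defects are supported on $q$.
We used the lemmas a bounded number of times.
Each use multiplies the exponent in our bounds by a constant, and lowers an area $A_i$ by at most the new value of $Y$.
So the stated inequalities hold if $\delta$ is a small enough absolute constant.
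\end{proof}

\subsection{Connecting good prototypes}
Call $\phi$ \emph{nearly good} if $\phi\equiv\phi^*\pmod{m_0}$ and its defects are supported on $q$.
In that case $v$ and $z$ are primitive.
By \eqref{eq:divides}, the numbers $[v,\Lambda_i]$, $[z,\Lambda_i]$, $\gcd(A_1,K_L)$ and $\gcd(A_2,K_R)$ divide 4.
These numbers, and the integers $K_L$ and $K_R$, depend only on $n$ and $\phi^*$.
In particular $(D_LG_R)^2$ and $(D_RG_L)^2$ divide $m_0$.

Two nearly good prototypes with the same $v$, $z$, $A_1$ and $A_2$ lie in the same orbit.
Indeed, Lemma~\ref{lem:twist} replaces the first lattice of one by that of the other.
The result is still nearly good, and the mirror of the lemma replaces the second lattice.

\begin{lemma}\label{lem:same-area}
For large $n$, two good prototypes with the same $A_2$, or with the same $A_1$, lie in the same orbit.
\end{lemma}
\begin{proof}
By symmetry, let $\phi$ and $\tilde\phi$ have the same $A_2$.
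Apply matrices congruent to the identity modulo $m$, so that $z=\tilde z=e_2$ and the entries of $v$ and $\tilde v$ are $O(n^{1/20})$.
Consider the vectors $w=(x,y)\equiv w_1^*\pmod{m_0}$ with
\[
n^{1/10}\le x\le2n^{1/10},\qquad n^{1/2}\le y\le2n^{1/2},
\]
and put $\tilde w=w+(v-\tilde v)/m_0$.
Since $v\equiv\tilde v\pmod{m_0^2}$, we have $\tilde w\equiv w_1^*\pmod{m_0}$.
Both $(\phi,w)$ and $(\tilde\phi,\tilde w)$ satisfy the inequalities $0<m_0\,w\wedge z<v\wedge w<A_1$.

Form the pairs \eqref{eq:pairs} for $(\phi,w)$ and for $(\tilde\phi,\tilde w)$, taking $M=j=m_0$ and letting $K_L'$ be the common value of $K_L$ on nearly good prototypes.
As in Lemma~\ref{lem:move}, these fourteen pairs are coprime and have contents supported on $q$.
By Lemma~\ref{lem:sieve}, we can choose $w$ so that all their gcds are supported on $q$.

The vector $w_1^*$ is nonzero modulo each prime dividing $q$, so Lemma~\ref{lem:replace} applies to both prototypes with $M=m_0$ and $e=1$.
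Follow it by the left move with $j=m_0$, which is trivial modulo $m_0$.
The two resulting prototypes are nearly good.
They have the same $z$ and $A_2$, and the same slit
\[
v+m_0(w+z)=\tilde v+m_0(\tilde w+z).
\]
Hence they also have the same $Y$ and $A_1$, and they lie in the same orbit.
\end{proof}

\begin{lemma}\label{lem:exist}
Let $n$ be large, and let $A_1,A_2\ge n/5$ be integers with $A_i\equiv A_i^*\pmod m$.
Suppose that $\gcd(A_1,K_L)$ and $\gcd(A_2,K_R)$ are supported on $q$, and that $Y=n-A_1-A_2$ lies in $[1,3n^{1/20}]$.
Then there is a good prototype with these areas.
\end{lemma}
\begin{proof}
We have $Y\equiv1\pmod m$, so $v=e_1$ and $z=(m,Y)$ are primitive and have the right residues.
By Lemma~\ref{lem:sieve}, choose $w_i\equiv w_i^*\pmod m$ such that $c(w_i)$, $\gcd(A_i,v\wedge w_i)$ and $\gcd(A_i,w_i\wedge z)$ are supported on $q$.
Then $c(w_i)=1$, so there is a $u_i\equiv u_i^*\pmod m$ with $u_i\wedge w_i=A_i$.
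As in Lemma~\ref{lem:replace}, the numbers $[v,\Lambda_i]$ and $[z,\Lambda_i]$ are supported on $q$, and hence divide 4.
So the slits embed, the six vectors generate $\ZZ^2$, and the prototype is good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:seed} and Section~\ref{subsec:prototypes}, the invariant of a primitive surface with $n$ squares is one of those listed for the parity of $n$.
Fix such an invariant.

Call an integer $B\in[2n/9,7n/9]$ \emph{standard} if $B\equiv A_2^*\pmod m$ and both $\gcd(B,K_R)$ and $\gcd(n-1-B,K_L)$ are supported on $q$.
By Lemma~\ref{lem:sieve}, every subinterval of length $n^{1/20}$ contains a standard integer.
For each standard $B$, Lemma~\ref{lem:exist} gives a good prototype $\phi_B$ with $(A_1,A_2)=(n-1-B,B)$.
In particular, the invariant occurs.

Let $\phi$ be good with $Y\le n^{1/20}$, and let $B\in[A_2-n^{1/20},A_2]$ be standard.
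Lemma~\ref{lem:exist} gives a good prototype $\psi$ whose tori have areas $A_1$ and $B$.
By Lemma~\ref{lem:same-area},
\[
\phi\sim\psi\sim\phi_B .
\]
Taking $\phi=\phi_{B'}$, where $B'$ is the next standard integer after $B$, shows that all the $\phi_B$ lie in one orbit.
Taking the prototype of Proposition~\ref{prop:good} shows that this orbit contains every primitive surface with $n$ squares and the given invariant.
\end{proof}

\subsection{Growth of orbits}\label{subsec:growth}
\begin{proof}[Proof of Corollary~\ref{cor:growth}]
By Theorem~\ref{thm:main}, it suffices to find at least a constant times $n^5$ primitive surfaces with each invariant, for large $n$.

First take a cylinder of height one and circumference $n$.
Divide its boundary components into five segments of integer lengths, and glue them in opposite cyclic orders.
The regular Weierstrass points are the five midpoints and two antipodal points on the core curve.
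If $k$ of the lengths are odd, the invariant is $(5-k,[k,1,1])$ for odd $n$ and $(5-k,[k,2,0])$ for even $n$.
For each possible $k\geq 1$, there are at least a constant times $n^4$ choices of lengths with gcd 1, and there are $n$ twists.

For the two remaining invariants, take two cylinders of height one and circumferences $s+l_1$ and $s+l_2+l_3$.
Glue them to each other along two segments of length $s$, and each to itself along the $l_i$, so that rotation by $\pi$ preserves the gluing.
If all $l_i$ are odd, the invariant is $(0,[3,3,1])$.
If $l_1,l_2$ are odd and $l_3,s$ are even, it is $(1,[2,2,2])$.
In each case there are at least a constant times $n^5$ choices of coprime lengths and twists.
In both constructions, each surface arises a bounded number of times.
\end{proof}

\appendix
\section{Initial Prototypes}\label{app:seed}
We use three known results about the locus of area one surfaces in $\Hyp$.
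\begin{enumerate}
\item Every closed $\SL(2,\RR)$-invariant subset is a finite union of affine invariant submanifolds (Eskin--Mirzakhani \cite{EM} and Eskin--Mirzakhani--Mohammadi \cite{EMM}).
\item Every proper affine invariant submanifold is a closed orbit (Nguyen--Wright \cite{NW}).
\item For every large prime $\ell$, the cover given by a symplectic basis of $H_1(X,\FF_\ell)$ is connected, and the Teichm\"uller flow on it is ergodic.
Connectedness holds because the monodromy group contains the level two subgroup \cite{ACampo,AMY}.
Ergodicity goes back to Masur and Veech; for these covers see Magee \cite{Magee}, who proves exponential mixing.
\end{enumerate}
By (1) and (2), every nonempty open set meets all but finitely many closed orbits.
We will find an open set whose surfaces have many prototypes, and show that $G_LG_R$ cannot be large for all of them.

\begin{proof}[Proof of Proposition~\ref{prop:seed}]
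For $\phi:H\to\RR^2$, let $\varpi(\phi)$ be the linear form on $\bigwedge^2H$ that sends $x\wedge y$ to $\phi(x)\wedge\phi(y)$.
It is unchanged by $\SL(2,\RR)$, and it lies in the affine cone over the Grassmannian $\mathrm{Gr}(2,6)$.

\smallskip\noindent\textbf{Many prototypes.}
Choose a surface $X_0$ of area one whose lifts have dense orbits in all the covers in (3).
Choose it also so that, for its period map $\phi_0:H\to\RR^2$, no nonzero rational homogeneous function on the cone vanishes at $\varpi(\phi_0)$.
Almost every surface has both properties.

Let $\mathcal C\subset\Sp(H)$ be the set of changes of marking $\gamma$ that come from a presentation $X_0=X(\phi_0\gamma)$ with $A_1,A_2>0.3$.
Having such a presentation is an open and $\SL(2,\RR)$-invariant condition, so $\mathcal C$ surjects onto $\Sp(6,\FF_\ell)$ for every large $\ell$.
An integer polynomial vanishing on $\mathcal C$ therefore vanishes on $\Sp(6,\ZZ)$.
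Thus $\mathcal C$ is Zariski dense in $\Sp_6$.

Let $V\subset\bigwedge^2H$ be the kernel of the contraction with the symplectic form.
Then $V\otimes\QQ$ is an irreducible representation of dimension 14, and $V$ contains $z\wedge u_1$ and $v\wedge u_2$.
Fix a large $J$.
By irreducibility and Zariski density, we can choose $\gamma_1,\dots,\gamma_J\in\mathcal C$ one at a time so that any 14 of the vectors $\gamma_i(z\wedge u_1)$ are independent, and likewise for the $\gamma_i(v\wedge u_2)$.

\smallskip\noindent\textbf{An auxiliary polynomial.}
Let $R$ be the homogeneous coordinate ring of $\mathrm{Gr}(2,6)$ over $\QQ$.
It has Krull dimension 9, so the dimension of its graded piece $R_d$ is at least a constant times $d^8$.
Let $I_i$ be the ideal generated by the linear forms $\gamma_i(z\wedge u_1)$ and $\gamma_i(z\wedge w_1)$.
Define $I_i'$ in the same way from $v\wedge u_2$ and $v\wedge w_2$.

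The equations $z\wedge u_1=z\wedge w_1=0$ say that $z=0$ or that $u_1$ and $w_1$ are both parallel to $z$, so they cut out a locus of codimension two.
The $2J$ quotient rings are isomorphic graded rings of Krull dimension 7, and their pieces of degree $d$ have dimension $O(d^6)$.
So for some $d=O(\sqrt J)$, a nonzero $F\in R_d$ lies in every $I_i$ and $I_i'$.
After clearing denominators, $F$ is a combination of each pair of generators whose coefficients are integer polynomials.

Take a small neighborhood $U$ of $X_0$ on which the $J$ presentations persist and $F(\varpi)$ is bounded and nonzero.
For large $n$, the $\SL(2,\RR)$-orbit of any primitive surface $X$ with $n$ squares, rescaled to area one, meets $U$.
So $X$ has a period map $\phi:H\to\ZZ^2$ such that each $\phi\gamma_i$ is a prototype for $X$ with $A_1,A_2>0.3n$.
Moreover, for $\varpi=\varpi(\phi)$, the integer $F(\varpi)$ is nonzero and is $O(n^d)$.
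From here on, implied constants may depend on $J$.

\smallskip\noindent\textbf{Comparing the prototypes.}
Let $G_i$ be the value of $G_R$ for $\phi\gamma_i$.
It is the gcd of the values at $\varpi$ of the two generators of $I_i$, so it divides $F(\varpi)$.

No prime $p$ divides all values of $\varpi$ on $V$.
Otherwise $\varpi$ would be a multiple of the symplectic form modulo $p$, whereas it has rank two modulo $p$ because $\phi$ is surjective.
By the choice of the $\gamma_i$, a common divisor of any 14 of the $G_i$ therefore divides a fixed integer $C_1$.
Comparing valuations at each prime gives
\[
G_1\cdots G_J\ \text{ divides }\ C_1^{J}\,F(\varpi)^{13}.
\]
The same argument applies to the values of $G_L$.
Hence one of the $J$ prototypes has $G_LG_R=O(n^{26d/J})$.
Since $d$ is at most an absolute constant times $\sqrt J$, we may choose $J$ at the outset so that $26d/J<\delta$.
\end{proof}

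\end{document}
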